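# Birational automorphism groups in a family of minimal models

Claude

*Autonomous unpublished manuscript*

**Abstract.** In any family of good minimal models there is one Zariski open set over which the birational automorphism group of the generic fibre embeds in that of every fibre, modulo identity components. The image is exactly the stabilizer of the generic Néron–Severi space. It follows that, when $h^{2,0}=0$, only finitely many such groups occur in a family, and birational equivalence is a Zariski closed relation. Neither the cone conjecture nor finite generation of the groups is assumed.

## Introduction

Oguiso [Og] proved that in a projective family of K3 surfaces over a disc, a subgroup of finite index in the generic automorphism group acts on all but finitely many fibres. Denisi, Onorati, Rizzo and Viktorova [DORV] extended this to birational automorphisms of hyperkähler manifolds. In both settings there is a Torelli theorem, and the groups are finitely generated.

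Neither tool is available in general. For Calabi–Yau manifolds, finite generation is a prediction of the Morrison–Kawamata cone conjecture. Each birational automorphism of the generic fibre survives over some open subset of the base, but that subset could shrink indefinitely as the automorphism varies. We show that it does not, in every dimension and every non-negative Kodaira dimension. We also determine which birational maps of a special fibre come from the generic fibre.

We work over $\mathbf C$. A *minimal model* is a $\mathbf Q$-factorial terminal projective variety $X$ with $K_X$ nef. It is *good* if $K_X$ is semiample. Projective manifolds with $c_1=0$ are good minimal models, and varieties of general type and non-uniruled threefolds are birational to good minimal models. According to the recent preprints [OA], [HJL], so is every non-uniruled variety. Our proofs do not use these two preprints.

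For a minimal model $X$, the group $\operatorname{Aut}^0(X)$ is an abelian variety and is the identity component of $\operatorname{Bir}(X)$ [Ha]. Put
$$\Gamma(X):=\operatorname{Bir}(X)/\operatorname{Aut}^0(X),$$
and put $\Gamma(Y):=\Gamma(X)$ for $Y$ birational to $X$. If the irregularity is zero, this is the whole group $\operatorname{Bir}(Y)$. It acts on the space $N^1(X)$ of $\mathbf Q$-divisors modulo numerical equivalence.

A *family of good minimal models* is a flat projective morphism $\mathcal X\to S$ to an irreducible variety whose closed fibres $X_t$ are good minimal models. Let $X_{\bar\eta}$ be the geometric generic fibre and $\Lambda:=N^1(X_{\bar\eta})$. For $t$ in a dense open set, specialization embeds $\Lambda$ as a subspace $\Lambda_t\subset N^1(X_t)$. The inclusion is strict precisely when the Picard number jumps.

**Main Theorem.** *Let $\mathcal X\to S$ and $\mathcal X'\to S$ be families of good minimal models. There is a proper Zariski closed subset $\mathcal F\subset S$ such that the following hold for every $t\in S-\mathcal F$.*

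1. *Specialization induces an isomorphism*
$$\Gamma(X_{\bar\eta})\ \simeq\ \{g\in\Gamma(X_t)\mid g_*\Lambda_t=\Lambda_t\}.$$
*In particular, $\Gamma(X_{\bar\eta})$ is a subgroup of $\Gamma(X_t)$, and it is the whole group if the Picard number does not jump at $t$.*
2. *The specializations of the birational maps $X_{\bar\eta}\dashrightarrow X'_{\bar\eta}$ are exactly the birational maps $X_t\dashrightarrow X'_t$ which carry $\Lambda_t$ onto $\Lambda'_t$.*
3. *If $K_{X_{\bar\eta}}\equiv0$, the closed movable cones satisfy $\overline{\operatorname{Mov}}(X_{\bar\eta})=\overline{\operatorname{Mov}}(X_t)\cap(\Lambda_t\otimes\mathbf R)$.*

**Corollary.** *Let $\mathcal Y\to S$ be a smooth projective family, over a variety $S$, of manifolds having good minimal models.*

1. *If $h^{2,0}(Y_t)=0$, then $S$ is a finite union of locally closed subsets on each of which $\Gamma(Y_t)$ is constant up to isomorphism.*
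2. *If $h^{2,0}(Y_t)=0$, then $\{(s,t)\mid Y_s\text{ is birational to }Y_t\}$ is Zariski closed in $S\times S$.*
3. *If the family is defined over $\overline{\mathbf Q}$, then $\Gamma(Y_t)\simeq\Gamma(Y_{\bar\eta})$ for a Zariski dense set of $t\in S(\overline{\mathbf Q})$.*

The examples in [Og] show that $\mathcal F$ cannot be omitted. They also show that the subgroup in Theorem (1) can have infinite index on a dense set, so Corollary (1) needs the hypothesis on $h^{2,0}$. Corollary (2) is false for uniruled manifolds with $h^{2,0}=0$, by the example of Hassett, Pirutka and Tschinkel [HPT].

Generic deformation invariance of cones was proved by Choi, Li, Li and Zhou [CLLZ] for varieties satisfying an axiomatic form of the cone conjecture. Serebrennikov [Se] proved that the fibres birational to one *fixed* good minimal model form a constructible set. His finiteness theorem, which goes back to Szendrői [Sz] for Calabi–Yau threefolds, is an essential input here.

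For biregular automorphisms we obtain the following.

**Proposition.** *In the Main Theorem, let $t\in S-\mathcal F$.*

1. *Every automorphism of $X_t$ preserving $\Lambda_t$ is the specialization of an automorphism of $X_{\bar\eta}$.*
2. *If the fibres are smooth threefolds, every automorphism of $X_{\bar\eta}$ specializes to an automorphism of $X_t$.*
3. *If they are smooth Calabi–Yau threefolds, with $h^1(\mathcal O)=h^2(\mathcal O)=0$, then $X_t$ and $X_{\bar\eta}$ have the same automorphism group and the same ample cone.*

We do not know whether Proposition (2) holds in dimension at least four. There we prove only that an automorphism specializes to a birational map which is an isomorphism in codimension one.

The main step is to exclude, outside $\mathcal F$, all flops of the total space whose centre contains a divisor $E$ of the fibre. If $[E]\notin\Lambda_t$, we construct an extra Hodge tensor of bounded norm. If $[E]\in\Lambda_t$, the flop acts as a reflection, and the finiteness theorem turns this reflection into an involution that cannot exist. The link between such flops and reflections is due to Burns and Rapoport [BR] for K3 surfaces; see [Wi], [Lu] for Calabi–Yau threefolds.

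Section 1 contains the proofs of the Main Theorem and the Corollary, and Section 2 that of the Proposition.

## 1. Proof of the Main Theorem

We use the negativity lemma, inversion of adjunction and the contraction theorem as in [KM2], and the minimal model program (MMP) for klt pairs with big boundary [BCHM]. We also use the following results.

**(A)** ([KM1, 12.1.10], [dFH, §3].) In a flat family of terminal varieties, $\mathbf Q$-factoriality is an open condition. A flat family over a smooth curve is $\mathbf Q$-factorial and terminal near any fibre with these properties.

**(B)** ([Se, Theorems A and B].) In a flat projective family of klt varieties with semiample canonical divisor, the fibres isomorphic to a given such variety form a constructible set. The good minimal models in one birational class which have a very ample divisor of degree at most $d$ fall into finitely many isomorphism classes.

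**(C)** ([CDK].) For a polarized integral variation of Hodge structure of weight zero on a smooth variety, the integral Hodge classes of norm at most a given bound form an algebraic variety, finite over the base.

Polarizations are always understood as numerical classes. From (B) we deduce:

**(B′)** *In one birational class there are, up to isomorphism, only finitely many pairs $(M,A)$ with $M$ a good minimal model and $A$ very ample of degree at most $d$.*

Indeed, we may fix $M$. Its embeddings of degree at most $d$ give points of finitely many Hilbert schemes. Let $Q$ be a component of the closure of these points. Over a dense open subset of $Q$, the fibres are klt with semiample canonical divisor. By (B), they are all isomorphic to $M$ over a smaller open subset. One of the countably many components of the Isom scheme then dominates $Q$, and along it the polarization induced on $M$ is constant. Noetherian induction gives (B′).

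### Choice of $\mathcal F$

Let $n$ be the dimension of the fibres. We may replace $S$ by a dense open subset or by a generically finite cover, since the image of such a cover contains a dense open set. After finitely many such replacements, $S$ is smooth and conditions (a)–(c) below hold. We shall then prove the theorem with $\mathcal F=\emptyset$.

**(a)** A multiple of $K_{\mathcal X/S}$ defines a morphism $\mathcal X\to\mathcal B$ over $S$ which restricts to the Iitaka fibration $X_t\to B_t$ on every fibre. The space $\Lambda$ is spanned by line bundles on $\mathcal X$. There is a line bundle $H$ on $\mathcal X$ such that, for all $t$, every line bundle numerically equivalent to $H|_{X_t}$ is very ample and has no higher cohomology. Such an $H$ exists because numerically trivial line bundles are bounded. The same holds for $\mathcal X'$, with a line bundle $H'$.

**(b)** Apply (B′) to the birational class of $X_{\bar\eta}$, with $d$ the larger of the degrees of $H$ and $H'$. The resulting pairs extend to polarized families of good minimal models $(\mathcal X_j,H_j)\to S$, $1\le j\le k$. For any two of
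$$(\mathcal X,H),\ (\mathcal X',H'),\ (\mathcal X_1,H_1),\ \dots,\ (\mathcal X_k,H_k),$$
equal or not, the scheme of polarized isomorphisms is of finite type over $S$. We require it to be smooth over $S$, possibly empty. In particular, $\mathcal A:=\operatorname{Aut}^0(\mathcal X/S)$ is an abelian scheme, open and closed in $\operatorname{Aut}(\mathcal X/S,H)$.

**(c)** There is a simultaneous resolution $\widetilde{\mathcal X}\to\mathcal X$, which is an isomorphism over the smooth loci of the fibres. The spaces
$$V_t:=H^2(\widetilde X_t,\mathbf Q)/\langle\text{exceptional divisors}\rangle$$
form a polarizable variation of Hodge structure. Its lattice is the image of integral cohomology, and the Hodge classes in $V_t$ form $N^1(X_t)$. Write
$$V=\Lambda\oplus T,$$
where $T$ has no non-zero Hodge class at a very general point. Fix a polarization $q_0$ of $T$.

After a finite étale cover, all Hodge endomorphisms of a very general $T_u$ are global. They form a semisimple $\mathbf Q$-algebra $R$. If $R'$ is its commutant, then
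$$\operatorname{End}(T)=R'\oplus[R,\operatorname{End}(T)]$$
as variations of Hodge structure. Let $P$ be the projection onto $R'$.

Choose a monodromy-invariant lattice in $\operatorname{End}(T)$ containing $P(\operatorname{pr}_T\circ e|_T)$ for all integral endomorphisms $e$ of $V$. Write $\dagger$ for the $q_0$-adjoint. We require:

$(*)$ *For every $t\in S$, each Hodge endomorphism $f$ of $T_t$ in this lattice with $\operatorname{tr}(ff^\dagger)\le4$ belongs to $R$.*

By (C), the points where $(*)$ fails form a constructible set. This set contains no very general point, so we may remove its closure.

### Models over a curve

Choose a countable algebraically closed field over which the algebraic data above are defined. From now on, "very general" means generic over this field and Hodge generic for $T$ and $\operatorname{End}(T)$.

Fix $t\in S$. Take a smooth irreducible affine curve $C\to S$ through $t$ and through a very general point. We again write $t$ for the chosen point of $C$, and $\mathcal X,\mathcal X',\mathcal B$, and so on, for the pull-backs.

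The geometric generic fibres over $S$ and over $C$, and the very general closed fibres, differ only by isomorphisms of their ground fields, compatibly with our data. So we may take $X_{\bar\eta}$ to be the geometric generic fibre over $C$. Likewise, the list in (b) is complete at every very general point. Everything below remains valid if $C$ is shrunk around $t$ or replaced by a finite cover.

By (A), $\mathcal X$ is $\mathbf Q$-factorial and terminal. A *model* will mean a $\mathbf Q$-factorial terminal variety $\mathcal W$, projective over $C$ with $K_{\mathcal W}$ relatively nef, together with a birational map $\mathcal X\dashrightarrow\mathcal W$ over $C$. This map is crepant and is an isomorphism in codimension one. Hence $\mathcal W$ maps to $\mathcal B$, the divisor $K_{\mathcal W}$ is $\mathbf Q$-linearly trivial over $\mathcal B$, and $N^1(\mathcal W/C)=\Lambda$. The MMP over $\mathcal B$ for the transform of an ample divisor of $\mathcal W$ decomposes $\mathcal X\dashrightarrow\mathcal W$ into flops.

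The pair $(\mathcal W,W_t)$ is crepant to the plt pair $(\mathcal X,X_t)$. Thus $W_t$ is normal and, by adjunction, crepant birational to $X_t$. Since $X_t$ is terminal, **every prime divisor of $W_t$ is the transform of a prime divisor of $X_t$**. The fibre $W_t$ is canonical, and it is terminal exactly when $X_t\dashrightarrow W_t$ contracts no divisor.

All these fibres have rational singularities. So numerically trivial $\mathbf Q$-Cartier divisors remain $\mathbf Q$-Cartier and numerically trivial under the transforms used below. When $W_t$ is terminal, restriction to $W_t$ followed by transform to $X_t$ therefore defines a linear map
$$\operatorname{res}_{\mathcal W}:\Lambda\longrightarrow N^1(X_t).$$
The map $\operatorname{res}_{\mathcal X}$ is injective with image $\Lambda_t$.

Call a map of models $\mathcal W\dashrightarrow\mathcal W'$ *tame* if it is an isomorphism near the generic point of every prime divisor of $W_t$. If it is tame and $W_t$ is terminal, then $W'_t$ is terminal and $\operatorname{res}_{\mathcal W'}=\operatorname{res}_{\mathcal W}$.

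The first claim uses the method of running an MMP in a family; compare [KM1], [dFH].

**Claim 1.** *Let $\mathcal W$ be a model with $W_t$ terminal. Let $D\in\Lambda$ be such that $\operatorname{res}_{\mathcal W}(D)$ is big and movable. Then there is a tame map $\mathcal W\dashrightarrow\mathcal W'$ with $D$ nef and big over $\mathcal B$ on $\mathcal W'$.*

*If $\operatorname{res}_{\mathcal W}(D)$ is the transform of an ample class $A$ on a minimal model $M$ of $X_t$, then the induced map $W'_t\dashrightarrow M$ is an isomorphism, and $D$ is ample near $W'_t$.*

*Proof of Claim 1.* Let $L$ be ample on $\mathcal W$, and put $D_\lambda=(1-\lambda)L+\lambda D$. For rational $\lambda\in[0,1]$, the class $\operatorname{res}_{\mathcal W}(D_\lambda)$ is big and movable.

Suppose that $D_\lambda$ is big over $\mathcal B$. We can then run a terminating $D_\lambda$-MMP over $\mathcal B$. Assume inductively that the steps so far are tame flops. If the next exceptional locus contained a prime divisor of the fibre over $t$, that divisor would be covered by $D_\lambda$-negative curves. This contradicts movability. In particular, the step is not divisorial: a whole fibre cannot be contracted, and a horizontal divisor meets the fibre over $t$ in a divisor. So every step is a tame flop.

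It remains to see that $D_1=D$ is big over $\mathcal B$. Let $v(\lambda)$ be the volume of $D_\lambda$ on the generic fibre of $\mathcal W\to\mathcal B$. Let $v_t(\lambda)$ be the volume of $\operatorname{res}_{\mathcal W}(D_\lambda)$ on the generic fibre of $X_t\to B_t$. If these fibres are points, there is nothing to prove. Both functions are continuous, $v(0)>0$, and $v_t>0$ on $[0,1]$.

If $\lambda$ is rational and $v(\lambda)>0$, both volumes are top intersection numbers on the output of the above MMP. That output is flat over the discrete valuation ring $\mathcal O_{\mathcal B,B_t}$, so $v(\lambda)=v_t(\lambda)$. Hence $\{v>0\}$ is open and closed in $[0,1]$, and $v(1)>0$.

For the last assertion, change $A$ within its numerical class so that it is the transform of $D|_{W'_t}$. Both divisors are nef over $B_t$, and $W'_t\dashrightarrow M$ is an isomorphism in codimension one. By the negativity lemma, their pull-backs to a common resolution agree. As $A$ is ample, $W'_t\to M$ is a morphism. It is small and $M$ is $\mathbf Q$-factorial, so it is an isomorphism. $\square$

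**Claim 2.** *In Claim 1, suppose that $(M,A)=(X'_t,H')$. After a base change of $C$, the isomorphism $W'_t\simeq X'_t$ extends to an isomorphism $(\mathcal W',D)\simeq(\mathcal X',H')$ near $t$. The same holds with $(\mathcal X,H)$ in place of $(\mathcal X',H')$.*

*Proof of Claim 2.* Over a small disc $\Delta\ni t$, we have $H^2(\mathcal W'_\Delta,\mathbf Z)=H^2(M,\mathbf Z)$. A multiple of $c_1(A)$ is the class of a multiple of $D$. Therefore $c_1(A)$ maps to zero in $H^2(\mathcal W'_\Delta,\mathcal O)$, and is the class of a line bundle on $\mathcal W'_\Delta$. By (a), this bundle is very ample without higher cohomology on $M$, hence very ample on the nearby fibres.

For very general $u\in\Delta$, the fibre $W'_u$ is a minimal model of $X_u$, by (A). Thus $(W'_u,D)\simeq(X_{j,u},H_j)$ for some $j$. One index $j$ occurs for infinitely many $u$, so the corresponding Isom scheme dominates $C$. After a finite base change, the polarized generic fibres of $\mathcal W'$ and $\mathcal X_j$ are isomorphic.

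Near $t$, both total spaces are still $\mathbf Q$-factorial and terminal by (A). The resulting birational map is therefore an isomorphism in codimension one. It takes an ample class to an ample class, so it is an isomorphism.

We now have a point over $t$ of the scheme of polarized isomorphisms from $\mathcal X_j$ to $\mathcal X'$. This scheme is smooth by (b), so it has a section through that point after an étale base change. Composing with this section proves the claim. $\square$

**Claim 3.** *Let $\mathcal X\dashrightarrow\mathcal W$ be tame, and let $\pi:\mathcal W\to\mathcal Z$ be a flopping contraction over $\mathcal B$. If $\pi$ contracts a prime divisor $E$ of $W_t$, then $[E]\in\Lambda_t$.*

*Proof of Claim 3.* Write $[E]=E_\Lambda+E_T$ in $V_t$. We must show that $E_T=0$.

*A polarization adapted to $\pi$.* Let $\alpha$ be the pull-back of a very ample divisor on $\mathcal Z$. Let $\Sigma$ be the intersection of $n-2$ general members of $|\alpha|$. The terminal variety $W_t$ is smooth in codimension two. So, over a small disc $\Delta\ni t$, the map $\Sigma\to\Delta$ is a smooth family of surfaces lying in the smooth locus of $\mathcal W\to C$.

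By tameness, this smooth locus is identified with an open subset of $\widetilde{\mathcal X}_\Delta$ after removing a set of codimension at least two in each fibre. Such a removal does not change $H^2(\,\cdot\,,\mathbf Z)$. We obtain a morphism of variations of Hodge structure over $\Delta$,
$$V_u\longrightarrow H^2(W_u^{\rm reg},\mathbf Q)\longrightarrow H^2(\Sigma_u,\mathbf Q),$$
which respects integral classes and classes of divisors. Let $q$ be the pull-back of the intersection form of $\Sigma_u$.

At a very general $u$, the image of $T_u$ is orthogonal to all divisor classes. Hence $q(\Lambda,T)=0$, and the image of $T$ is primitive.

Moreover, $T$ maps injectively. Indeed, a non-zero holomorphic two-form $\sigma$ on a resolution of $W_t$ satisfies $\int\sigma\wedge\bar\sigma\wedge\alpha^{n-2}>0$, so it does not vanish on $\Sigma_t$. The kernel is thus a subvariation of $T|_\Delta$ of pure type $(1,1)$, and must be zero.

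Consequently $q$ polarizes $T|_\Delta$. Comparing at a very general point gives $q=q_0(a\,\cdot,\cdot)$ with $a\in R^\times$. In the same way, $R$ is stable under $q$-adjoints.

*An endomorphism of bounded trace.* If $\dim\pi(E)\le n-3$, then $E\cap\Sigma_t=\emptyset$. Then $q(E,T_t)=0$, so $E_T=0$.

Otherwise $E\cap\Sigma_t$ is a reduced union of curves $\ell_1,\dots,\ell_m$, which are components of general fibres of $E\to\pi(E)$. They are contracted by $\pi$ and are $K_{\Sigma_t}$-trivial, so $\ell_i^2=-2$. Since $E$ is irreducible, they belong to one irreducible family of complete curves in $W_t^{\rm reg}$, and are homologous there.

Thus $\ell(x):=x\cdot\ell_1$ is an integral linear form on $V_t$, with
$$q(E,x)=m\,\ell(x),\qquad \ell(E)=\ell_1\cdot\sum_i\ell_i\ge-2 .$$
Define a Hodge endomorphism of $T_t$ by
$$e(x):=-\ell(x)E_T=-\tfrac1m\,q(x,E_T)E_T .$$
The form $q$ is negative definite on the real $(1,1)$-classes of $T_t$. So $e$ is self-adjoint and positive semidefinite for the Hodge inner product of $q$. It also kills $T_t^{2,0}$.

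We have $q(E_\Lambda,\alpha)=q(E,\alpha)=0$ and $q(\alpha,\alpha)>0$. The Hodge index theorem on $\Sigma_t$ gives $q(E_\Lambda,E_\Lambda)\le0$. Therefore
$$\operatorname{tr}e=-\ell(E)+\tfrac1m\,q(E_\Lambda,E_\Lambda)\le2 .$$

*Removing the dependence on $q$.* Put $f:=P(e)$. It is a Hodge endomorphism in the lattice of $(*)$.

For the Hodge inner product of $q$, the algebra $R\otimes\mathbf C$ is stable under adjoints. Let $U$ be its compact group of unitary elements. Averaging conjugation over $U$ fixes the commutant and kills commutators with $R$. Hence
$$f=\int_U u\,e\,u^{-1}\,du .$$
It follows that $f$ is self-adjoint and positive semidefinite, that $\operatorname{tr}f=\operatorname{tr}e\le2$, and that $f$ kills $T_t^{2,0}$.

Since $f$ commutes with $a$, it is self-adjoint for $q_0$ as well. Thus
$$\operatorname{tr}(ff^\dagger)=\operatorname{tr}(f^2)\le4,$$
and $(*)$ gives $f\in R$. The image of $f$ is then a subvariation of $T$ of pure type $(1,1)$, so $f=0$. Hence $\operatorname{tr}e=0$, which means $E_T=0$. $\square$

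**Claim 4.** *For every model $\mathcal W$, the map $\mathcal X\dashrightarrow\mathcal W$ is tame.*

*Proof of Claim 4.* Suppose not. Decomposing into flops, we find a tame map $\mathcal X\dashrightarrow\mathcal W$ followed by a flop
$$\mathcal W\xrightarrow{\ \pi\ }\mathcal Z\xleftarrow{\ \pi^+\ }\mathcal W^+$$
such that $\pi$ contracts a prime divisor $E$ of $W_t$.

By Claim 3, every such $E$ is $\mathbf Q$-Cartier and numerically the restriction of a class in $\Lambda$. Since $\rho(\mathcal W/\mathcal Z)=1$, two distinct such divisors would have a non-zero combination which is numerically trivial over the normalization of $Z_t$. The negativity lemma excludes this, so $E$ is unique.

Write $E\equiv\delta|_{W_t}$ with $\delta\in\Lambda$. By the same lemma, $-\delta$ is $\pi$-ample. So $\delta$ is $\pi^+$-ample, and $\Lambda=\Lambda_\pi\oplus\mathbf Q\delta$, where $\Lambda_\pi$ consists of the classes pulled back from $\mathcal Z$.

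The flop is an isomorphism at the generic point of every prime divisor of $W_t$ other than $E$, and $W_t^+$ has no new prime divisors. Hence
$$\delta|_{W_t^+}\equiv-cE^+$$
for some $c\in\mathbf Q$. Here $E^+$ is the transform of $E$, understood to be zero if $E$ is contracted.

The maps $\pi$ and $\pi^+$ fail to be isomorphisms over the same subset of $\mathcal Z$. So $W_t^+$ contains a $\pi^+$-contracted curve. As $\delta$ is $\pi^+$-ample, we get $cE^+\ne0$, and the negativity lemma gives $c>0$. In particular, $W_t^+$ is terminal.

On $\Lambda_\pi$, both restriction maps are given by pull-back from $Z_t$. We conclude that
$$\operatorname{res}_{\mathcal W^+}=\operatorname{res}_{\mathcal X}\circ r,\qquad r|_{\Lambda_\pi}=\mathrm{id},\quad r(\delta)=-c\delta .$$

Apply Claims 1 and 2 to $\mathcal W^+$, with $D=r^{-1}(H)$ and $(M,A)=(X_t,H)$. After a base change, we get a composite
$$g:\mathcal X\dashrightarrow\mathcal W^+\dashrightarrow\mathcal W'\simeq\mathcal X$$
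which induces the identity on the function field of $X_t$. The middle map is tame, and base change does not affect the restriction maps. Therefore
$$\operatorname{res}_{\mathcal X}\circ g_*=\operatorname{res}_{\mathcal W'}=\operatorname{res}_{\mathcal X}\circ r,$$
and so $g_*=r$.

The map $g_*$ preserves the lattice of Weil divisor classes in $\Lambda$. Its determinant is thus $\pm1$, which gives $c=1$. Then $g^2$ fixes the ample class $H$, so it is an automorphism of $(\mathcal X,H)$. It is the identity on $X_t$, and hence a section of $\mathcal A$.

After an étale base change, there is a unique section $b$ of $\mathcal A$ with $b^2=g^2$ and $b(t)=1$. Conjugation by $g$ is an automorphism of the generic fibre of $\mathcal A$, and extends to the abelian scheme $\mathcal A$. By uniqueness, it fixes $b$. So $\iota:=gb^{-1}$ satisfies $\iota^2=1$.

Now $\iota$ acts on the discrete valuation ring $\mathcal O_{\mathcal X,X_t}$. It is trivial on the residue field and fixes a uniformizer $\tau$ coming from $C$. If $\iota\neq1$, there is a rational function $x\ne0$ with $\iota(x)=-x$. Multiplying by a power of $\tau$, we may assume that $x$ is a unit. Its residue then equals its own negative, which is impossible. (This argument is standard; compare [CJS].)

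Thus $g=b$ lies in $\mathcal A$ and acts trivially on $\Lambda$. This contradicts $g_*\delta=-\delta$. $\square$

*Proof of Theorem (2).* Choose compatible points over $t$ on all finite covers of $C$. A birational map $f:X_{\bar\eta}\dashrightarrow X'_{\bar\eta}$ is defined over one of these covers, and makes $\mathcal X'$ a model. It restricts to a birational map $f_t:X_t\dashrightarrow X'_t$. This defines specialization, which is compatible with composition.

By Claim 4,
$$(f_t)_*\circ\operatorname{res}_{\mathcal X}=\operatorname{res}'\circ f_*,\tag{1}$$
where $\operatorname{res}':\Lambda'\to N^1(X'_t)$ is restriction. So $f_t$ carries $\Lambda_t$ onto $\Lambda'_t$.

Conversely, let $h:X_t\dashrightarrow X'_t$ have this property. Then $h_*^{-1}H'=\operatorname{res}_{\mathcal X}(D)$ for some $D\in\Lambda$. Apply Claims 1 and 2 with $\mathcal W=\mathcal X$ and $(M,A)=(X'_t,H')$. They give a birational map $f$ with $f_t=h$. $\square$

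*Proof of Theorem (1).* The preceding proof also applies with $\mathcal X$ in place of $\mathcal X'$. So specialization maps $\operatorname{Bir}(X_{\bar\eta})$ onto the stabilizer of $\Lambda_t$. Since $\mathcal A$ is proper, it maps $\operatorname{Aut}^0(X_{\bar\eta})$ into $\operatorname{Aut}^0(X_t)$.

Suppose that $f_t\in\operatorname{Aut}^0(X_t)$. By formula (1), $f_*$ is the identity on $\Lambda$. So $f$ is a section of $\operatorname{Aut}(\mathcal X/C,H)$ meeting $\mathcal A$, and is therefore a section of $\mathcal A$. $\square$

*Proof of Theorem (3).* Here $\mathcal B=C$. Let $D$ be a rational class in the interior of $\overline{\operatorname{Mov}}(X_{\bar\eta})$. It is big and movable over $C$, so it becomes semiample after a sequence of flops. By Claim 4, $\operatorname{res}_{\mathcal X}(D)$ is movable.

Conversely, suppose that $\operatorname{res}_{\mathcal X}(D)$ is a rational class in the interior of $\overline{\operatorname{Mov}}(X_t)$. By Claim 1, $D$ is nef and big, hence semiample, on some model. So it is movable on $X_{\bar\eta}$.

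As $\Lambda_t$ contains an ample class, taking closures gives the equality. $\square$

*Proof of Corollary.* Let $Q\subset S$ be irreducible and closed. The geometric generic fibre over $Q$ is isomorphic, as a scheme, to a closed fibre, so it has a good minimal model. Over a generically finite cover of a dense open subset of $Q$, this model spreads out to a family of good minimal models, fibrewise birational to $\mathcal Y$.

The number $b_2-\rho$ is a birational invariant of projective manifolds. Hence $\Lambda_t=N^1(X_t)$ exactly when $\rho(Y_t)$ takes its generic value on $Q$. This always holds if $h^{2,0}=0$.

(1) By Theorem (1), $\Gamma(Y_t)$ is constant on a dense open subset of each $Q$. Noetherian induction finishes the proof.

(2) Apply Theorem (2) to the two families over an irreducible closed subset $Q\subset S\times S$. If their geometric generic fibres are not birational, then no pair of fibres over a dense open subset of $Q$ is birational. If they are birational, then so is every pair of fibres over $Q$, by specialization for non-ruled varieties [MM]. By Noetherian induction, the relation is a finite union of closed subsets.

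(3) The points of $S(\overline{\mathbf Q})$ with the generic Picard number are Zariski dense, by [An], [MP]. Theorem (1) applies to those which lie in a suitable dense open set. $\square$

## 2. Proof of Proposition

We keep the curve $C$ and the notation of Section 1.

*Proof of (1).* By Theorem (2), the given automorphism is $f_t$ for some $f\in\operatorname{Bir}(X_{\bar\eta})$. By formula (1), $f_*H$ is ample on $X_t$, hence on $X_{\bar\eta}$. So $f$ is an isomorphism in codimension one taking an ample class to an ample class. It is therefore an automorphism. $\square$

**Claim 5.** *If the fibres are smooth threefolds, no flopping contraction of $\mathcal X$ over $\mathcal B$ has its exceptional locus contained in $X_t$.*

*Proof of Claim 5.* By Claim 4, such a locus would have dimension one. It contains a contracted rational curve [Ka]. Let $\nu:\mathbf P^1\to\mathcal X$ be the normalization of this curve.

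The fourfold $\mathcal X$ is smooth and $\deg\nu^*K_{\mathcal X}=0$. So $\operatorname{Hom}(\mathbf P^1,\mathcal X)$ has dimension at least four at $\nu$. Since $\dim\operatorname{Aut}(\mathbf P^1)=3$, the image of $\nu$ moves. Its deformations are all contracted, so the exceptional locus has dimension at least two, a contradiction. $\square$

*Proof of (2).* Let $f\in\operatorname{Aut}(X_{\bar\eta})$. After replacing $C$, we may assume that $f$ is an automorphism over $C-\{t\}$. Then $f_*^{-1}H$ is ample over $C-\{t\}$. If $f$ were not an automorphism of $\mathcal X$, the first flop in its decomposition would have its exceptional locus in $X_t$. This contradicts Claim 5. $\square$

*Proof of (3).* Here $\Lambda_t=N^1(X_t)$ and $\operatorname{Aut}^0(X_t)$ is trivial. The assertion on automorphism groups follows from Theorem (1) and parts (1) and (2) above.

A class ample on $X_t$ is ample on $X_{\bar\eta}$. Conversely, let $D\in\Lambda$ be ample on $X_{\bar\eta}$. For small rational $\varepsilon>0$, the class $D-\varepsilon H$ is ample over $C-\{t\}$, after shrinking $C$. If it were not nef on $X_t$, the first step of its MMP would be a flopping contraction supported in $X_t$, contrary to Claim 5. So $D-\varepsilon H$ is nef on $X_t$, and $D$ is ample there. $\square$
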